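\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\la}{\mathtt{a}}
\newcommand{\lb}{\mathtt{b}}
\newcommand{\lc}{\mathtt{c}}
\newcommand{\ld}{\mathtt{d}}
\DeclareMathOperator{\dist}{dist}

\title[Embeddings and Generating Systems without Separation]
{Embeddings and Generating Systems of Self-Similar Sets without Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
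Let $0<\theta<1$. We construct a totally disconnected self-similar set
$E\subset\R$, generated by explicit maps with rational coefficients,
which contains a similar copy of every compact set of upper box
dimension less than $\theta$. This disproves the conjecture of Feng,
Huang and Rao that an affine embedding between totally disconnected
self-similar sets forces an arithmetic relation between their
contraction ratios. We also show that no algorithm decides whether two
planar systems of rational homotheties have the same attractor, and we
answer in the negative a question of Ma on graph-directed systems with
a common attractor.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

This paper asks how far a self-similar set restricts the systems of
similitudes which generate it, or which generate a part of it.

By an iterated function system (IFS) we mean a finite family $\Phi$ of
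contracting similitudes of $\R^d$. Its \emph{attractor} is the unique
non-empty compact set $K$ with $K=\bigcup_{\phi\in\Phi}\phi(K)$;
see~\cite{Hutchinson1981}. We then say that $K$ is \emph{self-similar}
and that $\Phi$ \emph{generates} $K$. The \emph{strong separation
condition} (SSC) requires the above union to be disjoint. The
\emph{open set condition} (OSC) requires a non-empty open set $U$ whose
images under the maps of $\Phi$ are disjoint and contained in $U$. With
or without these conditions, the Hausdorff dimension $\dimH K$ equals
the box dimension of $K$~\cite{Falconer1989}.

In the presence of separation, the attractor retains much information
about its generating systems. Feng and Wang~\cite{FengWang2009} proved
a logarithmic commensurability theorem for the contraction ratios of
systems on the line with a common attractor. Elekes, Keleti and
M\'ath\'e~\cite[Theorem~4.9]{ElekesKeletiMathe2010} extended it to all
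dimensions under the SSC; see also~\cite{DengLau2017,Algom2020}.
Ma~\cite{Ma2026}, completing work of Feng, Ruan and
Xiong~\cite{FengRuanXiong2023}, showed that if one generating system
satisfies the SSC, then so does every generating system with the OSC.

Feng, Huang and Rao proposed that the arithmetic restriction holds for
all embeddings, and that total disconnectedness can take the place of
separation~\cite[Conjecture~1.2]{FengHuangRao2014}.

\medskip
\noindent\textbf{Conjecture.}
\emph{Let $E,F\subset\R^d$ be totally disconnected non-singleton
self-similar sets, generated by systems with contraction ratios
$(\alpha_i)$ and $(\beta_j)$, respectively. If an invertible affine map
sends $F$ into $E$, then there are non-negative rational numbers
$t_{i,j}$ such that $\beta_j=\prod_i\alpha_i^{t_{i,j}}$ for every $j$.}
\medskip

The first cases were established in~\cite{FengHuangRao2014}. The
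solutions of Furstenberg's intersection conjecture by
Shmerkin~\cite{Shmerkin2019} and Wu~\cite{Wu2019} cover targets
$E\subset\R$ of dimension less than one whose generating maps have a
common ratio and are suitably separated. Further cases, which combine
separation with dimensional or arithmetic assumptions, appear
in~\cite{FengXiong2018,Algom2018,Algom2020,Baker2021,AlgomHochmanWu}.
The introduction of~\cite{HuRuanXiao2026} gives a recent account.

Our main result shows that the conjecture is false. For an odd positive
integer $q$, put
\begin{equation*}
D(q)=\{c\in\Z:|c|<q/2\},\qquad
g_{q,c}(x)=\frac{x+c}{q}\quad\text{for }c\in D(q).
\end{equation*}

\begin{theorem}\label{thm:main}
Let $a,b\geq3$ be coprime odd integers and let $0<\theta<1$. Choose an
integer $L\geq1$ so large that
\begin{equation}\label{eq:L}
15abL<(ba^L)^{1-\theta},
\end{equation}
and let $E\subset\R$ be the attractor of
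\begin{equation}\label{eq:PhiL}
\Phi_L=\{x\mapsto x/a\}\cup
\bigl\{g_{ba^j,c}:1\leq j\leq L,\ c\in D(ba^j),\ a\nmid c\bigr\}.
\end{equation}
Then $E$ is totally disconnected. Moreover, if $F\subset\R$ is a compact
set of upper box dimension less than $\theta$, then $E$ contains a
translate of $\lambda F$ for every sufficiently small $\lambda>0$.
\end{theorem}

In particular, one self-similar Cantor set contains copies of all
self-similar subsets of the line of dimension less than $\theta$,
whatever their contraction ratios.

\begin{corollary}\label{cor:FHR}
There is a totally disconnected self-similar set in $\R$, generated by
maps with ratios of the form $5^{-i}7^{-j}$, which contains a similar
copy of the middle-third Cantor set. The Feng--Huang--Rao conjecture
fails in $\R^d$ for every $d\geq1$.
\end{corollary}

We next consider the problem of describing all generating systems of a
given set. Under the SSC, the self-embeddings of the attractor reduce to
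a finite list~\cite[Lemma~4.8]{ElekesKeletiMathe2010}. Without
separation there is no effective description, even for systems made of
the planar homotheties
\begin{equation}\label{eq:integral}
z\mapsto\frac{\pm z+v}{q},\qquad v\in\Z^2,\quad q\in\{2,3,\ldots\}.
\end{equation}

\begin{theorem}\label{thm:undecidable}
There are an IFS $\Phi$ on $\R^2$ and a computable sequence of maps
$(h_n)_{n\geq1}$, all of the form~\eqref{eq:integral}, such that the
attractors $K$ of $\Phi$ and $K_n$ of $\Phi\cup\{h_n\}$ have the
following properties.
\begin{enumerate}
\item[(i)] For every $n$, either $K_n=K$ or $\dimH K_n>\dimH K$.
\item[(ii)] The set $\{n:K_n=K\}$ is not recursive.
\end{enumerate}
Consequently, no algorithm decides whether two systems of maps
\eqref{eq:integral} have the same attractor, whether their attractors
are bi-Lipschitz equivalent, or whether their attractors have the same
Hausdorff dimension.
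\end{theorem}

Dube~\cite{Dube1993} and Jolivet and Kari~\cite{JolivetKari2014} proved
undecidability results for affine and graph-directed affine systems.
Their constructions depend on contracting different coordinates at
different rates, which similitudes cannot do.

Finally, Ma asked whether the theorem of~\cite{Ma2026} extends to
graph-directed systems on a fixed graph~\cite[Question~5.1]{Ma2026}. It
does not.

\begin{theorem}\label{thm:graph}
There are two graph-directed systems of similitudes of $\R$, on the same
strongly connected graph with two vertices and with the same
non-singleton attractors, such that one satisfies the SSC and the other
satisfies the OSC but not the SSC.
\end{theorem}

We now compare the proof of Theorem~\ref{thm:main} with earlier
arguments. The usual approach to the conjecture magnifies an embedding
inside small pieces of $E$, and relies on the fact that boundedly many
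pieces of a given size lie near any point. For $\Phi_L$, the pieces
containing a point are indexed by pairs $(t,n)$, corresponding to the
ratio $b^{-t}a^{-n}$. The map $x\mapsto x/a$ ensures that, for each $t$,
a whole interval of values of $n$ is available. Its right endpoint moves
at speed $L$, while its left endpoint is advanced by runs of zero digits
in base $a$. A point can lie outside $E$ only if the left endpoint
overtakes the right one. This happens near a dense set of rational
numbers, but it requires nearly all digits to vanish. At scale $r$, the
exceptional points are therefore covered by $r^{-\kappa}$ intervals,
where $\kappa\to0$ as $L\to\infty$, and a random translate of
$\lambda F$ avoids all of them with positive probability.

The power bound is the essential point. Our set $E$ has positive
Lebesgue measure, as do the planar self-similar sets without interior
of Cs\"ornyei, Jordan, Pollicott, Preiss and Solomyak~\cite{CJPPS2006}.
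However, by a theorem of Bourgain~\cite{Bourgain1987}, a set of positive
measure need not contain an affine copy of the middle-third Cantor set.

Section~\ref{sec:digits} develops the digit array and proves the
covering estimate. Theorem~\ref{thm:main} and Corollary~\ref{cor:FHR}
are deduced in Section~\ref{sec:proof}. Sections~\ref{sec:undecidable}
and~\ref{sec:graph} contain the proofs of
Theorems~\ref{thm:undecidable} and~\ref{thm:graph}, and
Section~\ref{sec:questions} records the cases which we leave open.

\section{Digit arrays and a covering estimate}\label{sec:digits}

In this section $a,b\geq3$ are coprime odd integers, $L\geq1$ is
arbitrary, and $E$ is the attractor of~\eqref{eq:PhiL}. Let
$I=[-1/2,1/2]$. Every map $g_{q,c}$ sends $I$ into itself, so
$E\subset I$. We begin by exhibiting a dense set of points outside $E$.

\begin{lemma}\label{lem:holes}
The set $E$ contains no non-zero point of $\Z[1/b]$. In particular, $E$
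is totally disconnected.
\end{lemma}

\begin{proof}
Suppose that $x_0\in E\cap\Z[1/b]$ and $x_0\neq0$. Choose inductively
$\phi_k\in\Phi_L$ and $x_k\in E$ with $x_{k-1}=\phi_k(x_k)$. The inverse
maps have integer coefficients, so $x_k\in\Z[1/b]$ for all $k$.

No $x_k$ vanishes. Otherwise, take the least $k$ with $x_k=0$. Then
$\phi_k=g_{ba^j,c}$ with $j\geq1$ and $a\nmid c$, and $c=ba^jx_{k-1}$.
Hence $b^mc\in a\Z$ for some $m$. Since $a$ and $b$ are coprime, this
gives $a\mid c$, a contradiction.

As the $x_k$ are non-zero and bounded, infinitely many $\phi_k$ differ
from $x\mapsto x/a$. The inverse of each such map multiplies by a
multiple of $b$. Thus $x_k$ is an integer for large $k$, which is
impossible because $I\cap\Z=\{0\}$.
\end{proof}

We now give a sufficient condition for membership in $E$. Fix an
irrational $x\in I$. For integers $t,n\geq0$, write
\begin{equation*}
b^ta^nx=N(t,n)+x(t,n),\qquad N(t,n)\in\Z,\quad |x(t,n)|<1/2.
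\end{equation*}
Thus $x(0,0)=x$. Let $t\leq t'$, $n\leq n'$ and $q=b^{t'-t}a^{n'-n}$.
The integer $c=N(t',n')-qN(t,n)$ equals $qx(t,n)-x(t',n')$, so
$|c|<(q+1)/2$. Since $q$ is odd, $c\in D(q)$. Therefore
\begin{equation}\label{eq:step}
x(t,n)=g_{q,c}\bigl(x(t',n')\bigr),
\qquad\text{and}\qquad c\equiv N(t',n')\pmod a\quad\text{if }n'>n.
\end{equation}

\begin{definition}
The pair $(t,n)$ is \emph{good} if $a\nmid N(t,n)$, and \emph{bad}
otherwise. It is \emph{reachable} if $x=\phi(x(t,n))$ for some
composition $\phi$ of maps in $\Phi_L$, possibly empty, with ratio
$b^{-t}a^{-n}$.
\end{definition}

The only multiple of $a$ in $D(a)$ is $0$. Hence~\eqref{eq:step} gives
\begin{equation}\label{eq:bad}
x(t,n-1)=x(t,n)/a\qquad\text{if $n\geq1$ and $(t,n)$ is bad.}
\end{equation}
Set $n_0=0$ and
\begin{equation*}
n_t=\min\{n>n_{t-1}:(t,n)\text{ is good}\}\qquad\text{for }t\geq1.
\end{equation*}
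This minimum exists by~\eqref{eq:bad}, because the numbers $x(t,n)$ are
non-zero and bounded. The increments $n_t-n_{t-1}$ may well exceed $L$.
The next lemma shows that only their averages matter.

\begin{lemma}\label{lem:reach}
If $n_t\leq Lt$ for every $t\geq0$, then $x\in E$.
\end{lemma}

\begin{proof}
We prove by induction on $t$ that
\begin{equation}\label{eq:row}
(t,n)\text{ is reachable for all }n_t\leq n\leq Lt.
\end{equation}
This is clear for $t=0$. Assume it for $t-1$, and consider
$n=n_t,\ldots,Lt$ in increasing order.

Suppose that $(t,n)$ is good, and put $m=\min\{n-1,L(t-1)\}$. Then
$n_{t-1}\leq m\leq L(t-1)$, so $(t-1,m)$ is reachable. Moreover,
$1\leq n-m\leq L$. By~\eqref{eq:step},
\begin{equation*}
x(t-1,m)=g_{ba^{n-m},c}\bigl(x(t,n)\bigr)\qquad\text{with }a\nmid c.
\end{equation*}
This map belongs to $\Phi_L$, so $(t,n)$ is reachable.

Suppose that $(t,n)$ is bad. Then $n>n_t$, so $(t,n-1)$ is already known
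to be reachable. By~\eqref{eq:bad}, so is $(t,n)$. This
proves~\eqref{eq:row}.

For every $t$ we have thus found a composition $\phi$ of ratio at most
$b^{-t}$ with $x\in\phi(I)$. Since $\phi(E)\subset E\cap\phi(I)$, it
follows that $\dist(x,E)\leq b^{-t}$. Hence $x\in E$.
\end{proof}

\begin{lemma}\label{lem:cover}
There are sets $U_1,U_2,\ldots$ such that $U_t$ is a union of at most
$(3abL)^t$ intervals of length $(ba^L)^{-t}$, and
\begin{equation*}
I\setminus E\subset\mathbb Q\cup\bigcup_{t\geq1}U_t.
\end{equation*}
\end{lemma}

\begin{proof}
Let $x\in I\setminus E$ be irrational. By Lemma~\ref{lem:reach}, there
is a least $t\geq1$ with $n_t>Lt$. By~\eqref{eq:step},
\eqref{eq:bad} and the definition of $n_s$, there are digits
$c_s\in D(b)$ and $c_s'\in D(a)$ such that
\begin{align*}
x(s-1,n_{s-1})&=b^{-1}\bigl(x(s,n_{s-1})+c_s\bigr)
&&\text{for }1\leq s\leq t,\\
x(s,n_{s-1})&=a^{-(n_s-n_{s-1})}\bigl(x(s,n_s)+c_s'\bigr)
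&&\text{for }1\leq s<t,\\
x(t,n_{t-1})&=a^{-(Lt-n_{t-1})}\,x(t,Lt).
\end{align*}
Composing these identities places $x$ in an interval of length
$b^{-t}a^{-Lt}$. This interval depends only on $t$, on the digits, and
on the set $\{n_1,\ldots,n_{t-1}\}\subset\{1,\ldots,L(t-1)\}$. For a
given $t$, the number of possibilities is at most
\begin{equation*}
b^ta^{t-1}\binom{L(t-1)}{t-1}\leq b^ta^{t-1}(3L)^{t-1}\leq(3abL)^t.
\end{equation*}
Let $U_t$ be the union of the resulting intervals.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:holes}, $E$ is totally disconnected. Let $F$ be as in
the statement. We may assume that $0\in F$. There is a constant $C$ such
that, for every $r>0$, the set $F$ is covered by at most
$\max\{1,Cr^{-\theta}\}$ intervals of length $r$. Let $\lambda>0$ be so
small that $C\lambda^\theta\leq1$ and $\lambda F\subset[-1/4,1/4]$. Then
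$\lambda F$ is covered by at most $r^{-\theta}$ intervals of length $r$
whenever $0<r\leq1$.

Let $U_t$ be as in Lemma~\ref{lem:cover}, and put $r_t=(ba^L)^{-t}$. The
translate $y+\lambda F$ meets $U_t$ exactly when $y\in U_t-\lambda F$.
This difference set is covered by at most $(3abL)^tr_t^{-\theta}$
intervals of length $2r_t$. By~\eqref{eq:L}, the Lebesgue measure of
$\bigcup_t(U_t-\lambda F)$ is therefore at most
\begin{equation*}
2\sum_{t\geq1}\bigl(3abL\,(ba^L)^{\theta-1}\bigr)^t
<2\sum_{t\geq1}5^{-t}=\frac12.
\end{equation*}
The set $\mathbb Q-\lambda F$ has measure zero, because $F$ does. Hence
some $y\in[-1/4,1/4]$ lies in none of these sets. For this $y$,
\begin{equation*}
y+\lambda F\subset I\setminus\Bigl(\mathbb Q\cup\bigcup_{t\geq1}U_t\Bigr)
\subset E.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FHR}]
Take $a=5$, $b=7$, $\theta=2/3$ and $L=16$. Condition~\eqref{eq:L}
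holds, since $15abL=8400$ and $7\cdot5^{16}>10^{12}$. The middle-third
Cantor set $F$ has dimension $\log2/\log3<2/3$, so $E$ contains a
similar copy of $F$. Its ratio $1/3$ is not a product of rational powers
of $5$ and $7$. This settles the case $d=1$.

For $d\geq2$, write $\rho_\phi$ for the ratio of $\phi\in\Phi_L$, and
let $E'\subset\R\times\R^{d-1}$ be generated by
\begin{equation*}
(x,y)\mapsto(\phi(x),\rho_\phi y+v),\qquad
\phi\in\Phi_L,\quad v\in\{0,1\}^{d-1}.
\end{equation*}
The first coordinate projection of $E'$ is $E$. Each of the others is
generated by a system whose distinct maps have ratios with sum less than
$2(1/5+1/28)<1$, so it has measure zero. Thus $E'$ is totally
disconnected. It contains $E\times\{0\}$, and hence a similar copy of
$F\times\{0\}$.
\end{proof}

\section{Proof of the undecidability theorem}\label{sec:undecidable}

We use the following theorem of Conway~\cite{Conway1972}, where
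$\N=\{1,2,\ldots\}$. There are $M\in\N$ and $f:\N\to\N$ such that
$f(n)/n$ depends only on $n$ modulo $M$, and the set
\begin{equation*}
H=\{n\in\N:f^j(n)=1\text{ for some }j\geq0\}
\end{equation*}
is not recursive. We shall arrange that $K_n=K$ if $n\notin H$, and that
$\dimH K_n>\dimH K$ if $n\in H$. Following a classical device in
automata theory (see, for example,~\cite{Ibarra1978}), the system $\Phi$
is built to recognize the words which fail to describe a computation.

\subsection{Encoding computations}
Let $A=\{\la,\lb,\lc,\ld\}$. A \emph{record} is a word
\begin{equation*}
\lc\,\la^{m_0}\ld\,\lb^{m_0}\,\lc\,\la^{m_1}\ld\,\lb^{m_1}\,\lc\cdots
\lc\,\la^{m_j}\ld\,\lb^{m_j}\,\lc,
\qquad m_0\in\N,\quad m_{i+1}=f(m_i),\quad m_j=1.
\end{equation*}
Thus $n\in H$ if and only if some record begins with $\lc\la^n\ld$. All
records belong to the regular language
$R=\lc(\la^+\ld\lb^+\lc)^*\la\ld\lb\lc$.

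For $1\leq r\leq M$, put $\ell_r=f(r+M)-f(r)\in\N$, so that
$f(r+jM)=f(r)+j\ell_r$. Define regular languages
\begin{align*}
V_1&=\ld(\la\lb)^*(\la^+\cup\lb^+),\\
V_2&=\bigcup_{r=1}^M\lc\lb^r\Bigl(\la^{f(r)}(\la^{\ell_r}\lb^M)^*\la^+
\ \cup\ \{\la^i:0\leq i<f(r)\}\{\la^i\lb^M:0\leq i\leq\ell_r\}^*\Bigr).
\end{align*}
Up to the order of the letters, $V_1$ consists of the words
$\la^m\ld\lb^{m'}$ with $m\neq m'$, and $V_2$ of the words
$\lb^{m'}\lc\la^m$ with $m'\geq1$ and $m\neq f(m')$. Hence a word fails
to be a record exactly when it lies outside $R$, or has a factor
$\lc v\lc$ with $v$ a rearrangement of a word in $V_1$, or has a factor
$\ld v\ld$ with $v$ a rearrangement of a word in $V_2$.

Introduce a second, underlined copy of $A$, and consider the regular
language
\begin{equation*}
W=(A^*\setminus R)\ \cup\ A^*\lc\,\underline{V_1}\,\lc A^*
\ \cup\ A^*\ld\,\underline{V_2}\,\ld A^*.
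\end{equation*}
Fix a finite automaton accepting $W$, with states $1,\ldots,k$ and
initial state $1$. Put $\mu=10k$ and $\nu=100k$. Choose primes
$p_\la>p_\lb>p_\lc>p_\ld>4\nu$, let $B$ be their product, and set
\begin{equation*}
q_i=Bp_i\quad(i\in A),\qquad(c_\la,c_\lb,c_\lc,c_\ld)=(1,2,3,4).
\end{equation*}
The four numbers $q_i$ are multiplicatively independent. For $i\in A$,
let
\begin{equation*}
G(i)=\{g_{q_i,c_i},\,g_{q_i,-c_i}\},\qquad
G(\underline i)=\{g_{q_i,c}:c\in D(q_i)\}.
\end{equation*}
For a word $w=w_1\cdots w_m$, let $G(w)$ be the set of compositions
$g_1\cdots g_m$ with $g_j\in G(w_j)$. It is invariant under the
involution $g\mapsto\bar g$ given by $\bar g(x)=-g(-x)$.

We have $g_{q,c}\,g_{q',c'}=g_{qq',cq'+c'}$, and $(c,c')\mapsto cq'+c'$
is a bijection from $D(q)\times D(q')$ onto $D(qq')$. Thus, for
$v=i_1\cdots i_m\in A^*$,
\begin{equation}\label{eq:blind}
G(\underline v)=\{g_{q,c}:c\in D(q)\},\qquad q=q_{i_1}\cdots q_{i_m}.
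\end{equation}
Let $\cG$ be the union of the sets~\eqref{eq:blind} over all non-empty
words $v$.

\begin{lemma}\label{lem:words}
Let $u\in A^*$ and $g\in G(u)$. Then $g\in G(w)$ for some $w\in W$ if
and only if $u$ is not a record.
\end{lemma}

\begin{proof}
By~\eqref{eq:blind}, $G(v)\subset G(\underline{v'})$ whenever $v$ is a
rearrangement of $v'$. Together with the above description of the words
which are not records, this gives the ``if'' part.

Conversely, let $g\in G(w)$ with $w=u_1\underline{v'}u_2\in W$, where
$u_1,v',u_2\in A^*$ and $v'$ may be empty. Comparing ratios shows that
$u$ is a rearrangement of $u_1v'u_2$. The eight intervals
$g_{q_i,\pm c_i}(I)$ are pairwise disjoint. Hence we may cancel common
factors on the left one at a time, and $u$ begins with $u_1$. The digit
of a composition is congruent modulo $B$ to the digit of its last
factor, and the eight numbers $\pm c_i$ are distinct modulo $B$. Hence
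we may also cancel on the right, and $u$ ends with $u_2$. Therefore
$u=u_1vu_2$, where $v$ is a rearrangement of $v'$, and $u$ is not a
record.
\end{proof}

\subsection{The planar system}
For $g=g_{q,c}$ and $s\in\Z$, define maps of $\R^2$ by
\begin{equation*}
[g](x,y)=(g(x),y/q),\qquad T_s(x,y)=(x,y+s),\qquad\tau(z)=-z.
\end{equation*}
Then $[g][g']=[gg']$, $\tau[g]=[\bar g]\tau$ and $\tau T_s=T_{-s}\tau$.
Let $\Phi$ consist of the following maps:
\begin{enumerate}
\item[(1)] $[g]$, for $g\in G(i)$ and $i\in A$;
\item[(2)] the single map $e=T_\mu[g_{q_\la,0}]T_{-\nu}$;
\item[(3)] $T_s[g]T_{-t}$, for each edge $s\to t$ of the automaton and
each $g\in G(w)$, where $w$ is the label of that edge;
\item[(4)] $T_1[g]$, for $g\in G(\lc)$;
\item[(5)] $T_s\tau e$, for each accepting state $s$;
\item[(6)] $\tau\phi$, for each map $\phi$ of type (3), (4) or (5).
\end{enumerate}
Let $\gamma_n\in G(\lc\la^n\ld)$ be the composition with all digits
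positive, and set
\begin{equation*}
h_n=T_1[\gamma_n]\tau.
\end{equation*}
All these maps have the form~\eqref{eq:integral}. Write $\cS$ for the
semigroup of maps generated by $\Phi$.

\begin{lemma}\label{lem:inclusion}
If $n\notin H$, then $h_n(K)\subset K$, and hence $K_n=K$.
\end{lemma}

\begin{proof}
Let $z\in K$, and choose an infinite coding of $z$ by maps of $\Phi$. If
it uses only maps of type (1), then $\tau z\in K$, since conjugation by
$\tau$ permutes these maps. Otherwise $z=[g]\phi(z')$, where $z'\in K$,
$g\in G(u)$ for some $u\in A^*$, and $\phi\in\Phi$ is not of type (1).
Then $\tau z=[\bar g]\tau\phi(z')$. If $\phi\neq e$, then
$\tau\phi\in\Phi$, and again $\tau z\in K$. Whenever $\tau z\in K$, we
have $h_n(z)\in K$, because $T_1[\gamma_n]\in\cS$.

In the remaining case $h_n(z)=T_1[g']\tau e(z')$, where
$g'=\gamma_n\bar g\in G(\lc\la^n\ld u)$. Since $n\notin H$, the word
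$\lc\la^n\ld u$ is not a record. By Lemma~\ref{lem:words}, $g'\in G(w)$
for the label $w$ of a path from $1$ to an accepting state $s$. Thus
$T_1[g']T_{-s}$ is a composition of maps of type (3). Following it by
the map $T_s\tau e$ of type (5) shows that $T_1[g']\tau e\in\cS$. So
$h_n(z)\in K$.
\end{proof}

For the case $n\in H$ we need a normal form and a counting formula for
the dimension.

\begin{lemma}\label{lem:normal}
A map has at most one expression of the form
\begin{equation}\label{eq:normal}
T_{\delta_0}[g_1]T_{\delta_1}[g_2]\cdots[g_r]T_{\delta_r}\tau^\varepsilon,
\end{equation}
where $r\geq1$, $g_j\in\cG$, $\varepsilon\in\{0,1\}$, the integers
$\delta_j$ satisfy $|\delta_j|\leq2\nu$, and $\delta_j\neq0$ for
$0<j<r$.
\end{lemma}

\begin{proof}
The sign of the linear part determines $\varepsilon$, so we may assume
that $\varepsilon=0$. Let $1/Q_j$ be the ratio of $g_j$, and put
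$Q=Q_1\cdots Q_r$. The map is $z\mapsto(z+(X,Y))/Q$, where $X$ is
congruent modulo $Q_r$ to the digit of $g_r$, and
\begin{equation*}
Y=\delta_r+Q_r\delta_{r-1}+Q_rQ_{r-1}\delta_{r-2}+\cdots+Q\delta_0.
\end{equation*}
Every $Q_j$ is divisible by $B>4\nu$, so $Y$ determines $\delta_r$. If
$r\geq2$, then $(Y-\delta_r)/Q_r\equiv\delta_{r-1}\pmod B$, and
$\delta_{r-1}$ is coprime to $B$. Since all prime factors of $Q$ divide
$B$, we get $Q_r=\gcd(Y-\delta_r,Q)$. This also holds for $r=1$. Thus
$Q_r$ is determined, and then $X$ determines $g_r$. Finally, $r=1$ if
and only if $Q_r=Q$. Cancel $[g_r]T_{\delta_r}$ and proceed by
induction.
\end{proof}

\begin{lemma}\label{lem:series}
Let $\Psi$ be an IFS of maps~\eqref{eq:integral} with attractor $K'$.
For $\alpha>0$, put $P_\Psi(\alpha)=\sum_\sigma\rho_\sigma^\alpha$,
where $\sigma$ runs over the distinct maps in the semigroup generated by
$\Psi$, and $\rho_\sigma$ is the ratio of $\sigma$. Then
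$P_\Psi(\alpha)<\infty$ if and only if $\alpha>\dimH K'$.
\end{lemma}

\begin{proof}
Let $\dimH K'<\beta<\alpha$. A map $\sigma$ of ratio $1/Q$ is determined
by a sign and by $\sigma(0)$, which is a point of $Q^{-1}\Z^2$ within
distance $O(1/Q)$ of $K'$. Since the box dimension of $K'$ is less than
$\beta$, there are $O(Q^\beta)$ such maps. The possible values of $Q$
involve finitely many primes, so $\sum_QQ^{\beta-\alpha}<\infty$. Hence
$P_\Psi(\alpha)<\infty$.

Conversely, suppose that $P_\Psi(\alpha)<\infty$. The distinct
compositions of $m$ maps of $\Psi$ form an IFS generating $K'$. Their
ratios tend to zero uniformly as $m\to\infty$, so for large $m$ they
satisfy $\sum\rho_\sigma^\alpha<1$. The similarity dimension of this IFS
is then less than $\alpha$, and so is $\dimH K'$.
\end{proof}

\begin{lemma}\label{lem:free}
If $n\in H$, then the semigroup generated by $\Phi\cup\{h_n\}$ contains
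a map $\sigma$ such that distinct finite sequences
$(\sigma_1,\ldots,\sigma_m)$ in $\cS$ give distinct maps
\begin{equation}\label{eq:product}
\sigma_1\sigma\,\sigma_2\sigma\cdots\sigma_m\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Let $u=\lc\la^n\ld u'$ be a record, and choose $g'\in G(u')$. Put
\begin{equation*}
\xi=h_n[g']=T_1\tau[\bar\gamma_ng'],\qquad\sigma=e\,\xi\,e,
\end{equation*}
and note that $\bar\gamma_ng'\in G(u)$.

Each map in $\Phi\cup\{\xi\}$ has the form
$T_s\tau^\varepsilon[g]T_{-t}$ with $g\in\cG$. We call $s$ its
\emph{source} and $t$ its \emph{target}. The list (1)--(6) shows the
following.
\begin{enumerate}
\item[(a)] All sources lie in $[-\mu,\mu]$, and all targets lie in
$\{0,\ldots,k\}\cup\{\nu\}$.
\item[(b)] A map of $\Phi$ with source in $\{0,\ldots,k\}$ has type (1),
(3) or (4). It has $\varepsilon=0$ and target in $\{0,\ldots,k\}$. If
its source is $0$, then so is its target.
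\item[(c)] The sources in $[-\mu,k-\mu]$ are the numbers $s-\mu$ with
$s$ an accepting state.
\end{enumerate}

Expand~\eqref{eq:product} as a word $\phi_1\phi_2\cdots$ over
$\Phi\cup\{\xi\}$. Let $s_l,t_l,\varepsilon_l$ be the data of $\phi_l$,
and put $\eta_l=(-1)^{\varepsilon_1+\cdots+\varepsilon_l}$. Move every
$\tau$ to the right end. This replaces some factors $[g]$ by $[\bar g]$,
and leaves the translation by $\eta_l(s_{l+1}-t_l)$ between the $l$-th
factor and the next. After deleting the zero translations between
factors, we obtain the normal form~\eqref{eq:normal}. Its factors
$[g_j]$ correspond to the \emph{runs} of the word, that is, the maximal
subwords in which each target equals the next source. Each occurrence of
$\xi$ lies between two copies of $e$, and is a run by itself.

Call an index $1<j<r$ \emph{marked} if
\begin{equation}\label{eq:marked}
g_j\in G(u)\quad\text{and}\quad
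(\delta_{j-1},\delta_j)=\eta\,(1-\nu,-\mu)\quad
\text{for some }\eta\in\{1,-1\}.
\end{equation}
We claim that the marked indices correspond exactly to the occurrences
of $\xi$. These occurrences are marked, since $\xi$ has source $1$,
target $0$ and $\varepsilon=1$, while $e$ has source $\mu$ and target
$\nu$.

Suppose that some other run $\phi_{l+1}\cdots\phi_{l'}$ is marked. Then
$|s_{l+1}-t_l|=\nu-1$. By (a), this forces $t_l=\nu$, $s_{l+1}=1$ and
$\eta=\eta_l$. By (b), every map of the run has type (1), (3) or (4), so
$\eta_{l'}=\eta$ and $t_{l'}\in\{0,\ldots,k\}$. The condition on
$\delta_j$ now reads $s_{l'+1}=t_{l'}-\mu$, and (c) shows that $t_{l'}$
is an accepting state. In particular $t_{l'}\neq0$, so by (b) no map of
the run has target $0$. Hence all of them have type (3), and they follow
a path from $1$ to an accepting state. Therefore $g_j\in G(w)$ for some
$w\in W$. Since $g_j\in G(u)$ and $u$ is a record, this contradicts
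Lemma~\ref{lem:words}. The claim follows.

By Lemma~\ref{lem:normal}, the map~\eqref{eq:product} determines its
marked indices, and hence $m$. Let $j$ be the first of them, with $\eta$
as in~\eqref{eq:marked}. Then
\begin{equation*}
\sigma_1e=T_{\delta_0}[g_1]T_{\delta_1}\cdots[g_{j-1}]\,
T_{-\eta\nu}\,\tau^{(1-\eta)/2},
\end{equation*}
so $\sigma_1$ is determined as well. Cancel $\sigma_1\sigma$ and repeat.
\end{proof}

The final step is the divergence argument used to compare critical
exponents of discrete groups; see~\cite{DalboOtalPeigne2000}.

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
If $n\notin H$, then $K_n=K$ by Lemma~\ref{lem:inclusion}. Let $n\in H$,
and let $\sigma$ be as in Lemma~\ref{lem:free}. The maps of type (1)
show that $\dimH K>0$, and Lemma~\ref{lem:series} gives
$P_\Phi(\dimH K)=\infty$. By monotone convergence, there is
$\alpha>\dimH K$ with $\rho_\sigma^\alpha P_\Phi(\alpha)\geq1$.
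Lemma~\ref{lem:free} then yields
\begin{equation*}
P_{\Phi\cup\{h_n\}}(\alpha)\geq
\sum_{m\geq1}\bigl(\rho_\sigma^\alpha P_\Phi(\alpha)\bigr)^m=\infty.
\end{equation*}
By Lemma~\ref{lem:series} again, $\dimH K_n\geq\alpha>\dimH K$. This
proves (i), and shows that $\{n:K_n=K\}=\N\setminus H$, which proves
(ii). Bi-Lipschitz maps preserve Hausdorff dimension, so by (i) the
three decision problems in the statement have the same answer for the
pair $\Phi$, $\Phi\cup\{h_n\}$. By (ii), none of them is decidable.
\end{proof}

\section{Proof of the graph-directed theorem}\label{sec:graph}

A graph-directed system~\cite{MauldinWilliams1988} is given by one set
equation for each vertex, with one term for each outgoing edge. The SSC
means that all these unions are disjoint. The OSC means that the
attractors can be replaced by non-empty open sets so that, in each
equation, the terms on the right are disjoint subsets of the set on the
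left.

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Let $f_c(x)=(x+c)/7$, and let $X,Y$ be the non-empty compact sets
satisfying
\begin{align}
X&=f_1(X)\cup f_{-1}(X)\cup f_3(X)\cup f_{-3}(X)\cup f_5(Y)\cup f_{-5}(-Y),
\label{eq:X}\\
Y&=f_1(Y)\cup f_{-1}(Y)\cup f_3(X)\cup f_5(Y).\label{eq:Y}
\end{align}
Both lie in $[-5/6,5/6]$, and hence in $J=(-1,1)$. The intervals
$f_c(J)$ with $c\in\{\pm1,\pm3,\pm5\}$ are disjoint subsets of $J$. So
both unions are disjoint, and neither set is a singleton.

We claim that
\begin{equation}\label{eq:XY}
X=Y\cup(-Y)\qquad\text{and}\qquad Y\cap(-Y)\neq\varnothing.
\end{equation}
For fixed $Y$, equation~\eqref{eq:X} has a unique non-empty compact
solution, and $-X$ is a solution. Hence $X=-X$. Let $Z$ be the union of
the last four terms in~\eqref{eq:X}. By~\eqref{eq:X} and~\eqref{eq:Y},
both $X$ and $Y\cup(-Y)$ solve $S=f_1(S)\cup f_{-1}(S)\cup Z$, so they
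coincide. Moreover, $Y$ and $-Y$ both contain the attractor of
$\{f_1,f_{-1}\}$. This proves~\eqref{eq:XY}.

We form two systems, keeping~\eqref{eq:Y} in both. To obtain $\Psi$,
substitute~\eqref{eq:Y} into the last two terms of~\eqref{eq:X}. To
obtain $\Phi$, substitute~\eqref{eq:X} into its own first term, and
replace the third term $f_3(X)$ by $f_3(Y)\cup f_3(-Y)$. In both systems
$X$ is the union of six copies of $X$ and six copies of $Y$, while $Y$
is the union of one copy of $X$ and three copies of $Y$. Thus $\Phi$ and
$\Psi$ have the same strongly connected graph and the same attractors.
The system $\Psi$ satisfies the SSC, and by~\eqref{eq:XY} the system
$\Phi$ does not.

It remains to check the OSC for $\Phi$. Let $U_X=J$ and
\begin{equation*}
U_Y=\bigcup_{m\geq0}\ \bigcup_{c_1,\ldots,c_m\in\{1,-1\}}
f_{c_1}\cdots f_{c_m}\bigl(f_3(J)\cup f_5(J)\bigr)\subset J.
\end{equation*}
These sets verify the OSC for~\eqref{eq:X} and~\eqref{eq:Y}, and this is
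preserved when~\eqref{eq:X} is substituted into itself. The set $-U_Y$
is given by the same formula with $-3,-5$ in place of $3,5$. No digit
string occurring in either formula is a prefix of another, so $U_Y$ and
$-U_Y$ are disjoint. Hence $f_3(U_Y)$ and $f_3(-U_Y)$ are disjoint
subsets of $f_3(U_X)$, and $\Phi$ satisfies the OSC.
\end{proof}

\section{Two questions on the line}\label{sec:questions}

The set in Theorem~\ref{thm:main} has dimension one, and its
construction needs two multiplicatively independent ratios. Our argument
therefore leaves the following forms of the conjecture undecided.

\begin{question}
Does the conclusion of the Feng--Huang--Rao conjecture hold, with no
separation assumption, when $E\subset\R$ and $\dimH E<1$? Does it hold
when $E$ is totally disconnected and its generating maps have a common
ratio?
\end{question}

In Section~\ref{sec:undecidable}, the first coordinate carries the word
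and the second carries the state of the automaton. The second coordinate
cannot simply be dropped, because the maps in $G(\underline i)$ already
generate an interval.

\begin{question}
Is there an algorithm which decides whether two systems of similitudes
of $\R$ with rational coefficients have the same attractor?
\end{question}

\begin{thebibliography}{99}

\bibitem{Algom2018}
A.~Algom, \emph{Affine embeddings of Cantor sets on the line},
J. Fractal Geom. \textbf{5} (2018), 339--350.

\bibitem{Algom2020}
A.~Algom, \emph{Affine embeddings of Cantor sets in the plane},
J. Anal. Math. \textbf{140} (2020), 695--757.

\bibitem{AlgomHochmanWu}
A.~Algom, M.~Hochman, M.~Wu,
\emph{New results on embeddings of self-similar sets via renormalization},
preprint, 2024.

\bibitem{Baker2021}
S.~Baker, \emph{New dimension bounds for $\alpha\beta$ sets},
arXiv:2102.05979.

\bibitem{Bourgain1987}
J.~Bourgain, \emph{Construction of sets of positive measure not
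containing an affine image of a given infinite structure},
Israel J. Math. \textbf{60} (1987), 333--344.

\bibitem{Conway1972}
J.~H.~Conway, \emph{Unpredictable iterations}, in: Proceedings of the
1972 Number Theory Conference, University of Colorado, Boulder, 1972,
49--52.

\bibitem{CJPPS2006}
M.~Cs\"ornyei, T.~Jordan, M.~Pollicott, D.~Preiss, B.~Solomyak,
\emph{Positive-measure self-similar sets without interior},
Ergodic Theory Dynam. Systems \textbf{26} (2006), 755--758.

\bibitem{DalboOtalPeigne2000}
F.~Dal'bo, J.-P.~Otal, M.~Peign\'e,
\emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis},
Israel J. Math. \textbf{118} (2000), 109--124.

\bibitem{DengLau2017}
Q.-R.~Deng, K.-S.~Lau, \emph{Structure of the class of iterated function
systems that generate the same self-similar set},
J. Fractal Geom. \textbf{4} (2017), 43--71.

\bibitem{Dube1993}
S.~Dube, \emph{Undecidable problems in fractal geometry},
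Complex Systems \textbf{7} (1993), 423--444.

\bibitem{ElekesKeletiMathe2010}
M.~Elekes, T.~Keleti, A.~M\'ath\'e, \emph{Self-similar and self-affine
sets: measure of the intersection of two copies},
Ergodic Theory Dynam. Systems \textbf{30} (2010), 399--440.

\bibitem{Falconer1989}
K.~J.~Falconer, \emph{Dimensions and measures of quasi self-similar sets},
Proc. Amer. Math. Soc. \textbf{106} (1989), 543--554.

\bibitem{FengHuangRao2014}
D.-J.~Feng, W.~Huang, H.~Rao,
\emph{Affine embeddings and intersections of Cantor sets},
J. Math. Pures Appl. \textbf{102} (2014), 1062--1079.

\bibitem{FengRuanXiong2023}
D.-J.~Feng, H.-J.~Ruan, Y.~Xiong, \emph{On separation properties for
iterated function systems of similitudes},
Methods Appl. Anal. \textbf{30} (2023), 17--26.

\bibitem{FengWang2009}
D.-J.~Feng, Y.~Wang, \emph{On the structures of generating iterated
function systems of Cantor sets},
Adv. Math. \textbf{222} (2009), 1964--1981.

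\bibitem{FengXiong2018}
D.-J.~Feng, Y.~Xiong, \emph{Affine embeddings of Cantor sets and
dimension of $\alpha\beta$-sets},
Israel J. Math. \textbf{226} (2018), 805--826.

\bibitem{HuRuanXiao2026}
D.-K.~Hu, H.-J.~Ruan, J.-C.~Xiao, \emph{Positive-measure intersections
of Bedford--McMullen carpets under similitudes}, arXiv:2610.09277.

\bibitem{Hutchinson1981}
J.~E.~Hutchinson, \emph{Fractals and self-similarity},
Indiana Univ. Math. J. \textbf{30} (1981), 713--747.

\bibitem{Ibarra1978}
O.~H.~Ibarra, \emph{Reversal-bounded multicounter machines and their
decision problems}, J. ACM \textbf{25} (1978), 116--133.

\bibitem{JolivetKari2014}
T.~Jolivet, J.~Kari, \emph{Undecidable properties of self-affine sets
and multi-tape automata}, arXiv:1401.0705.

\bibitem{Ma2026}
C.-Y.~Ma, \emph{Separation conditions for iterated function systems with
a common attractor}, arXiv:2609.17190.

\bibitem{MauldinWilliams1988}
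R.~D.~Mauldin, S.~C.~Williams,
\emph{Hausdorff dimension in graph directed constructions},
Trans. Amer. Math. Soc. \textbf{309} (1988), 811--829.

\bibitem{Shmerkin2019}
P.~Shmerkin, \emph{On Furstenberg's intersection conjecture,
self-similar measures, and the $L^q$ norms of convolutions},
Ann. of Math. (2) \textbf{189} (2019), 319--391.

\bibitem{Wu2019}
M.~Wu, \emph{A proof of Furstenberg's conjecture on the intersections of
$\times p$- and $\times q$-invariant sets},
Ann. of Math. (2) \textbf{189} (2019), 707--751.

\end{thebibliography}
\end{document}
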